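\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsfonts,amsmath,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\La}{\mathcal{L}}
\newcommand{\np}{\mathsf{n}}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\title[Long-range antiferromagnets in low dimensions]{The equilibrium states of long-range antiferromagnets in one and two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

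\begin{abstract}
The standard theorems excluding thermal order in dimension $d\le 2$ need pair couplings $J_{xy}$ that decay at least like $|x-y|^{-2d}$. Ferromagnets with slower decay do order. This paper treats the opposite sign, for both classical and quantum spins.

\noindent
We prove that it is enough for the matrix $(|x-y|^dJ_{xy})$ to be bounded from below. This covers every summable antiferromagnetic power law, together with arbitrary short-range terms. In one dimension the equilibrium state is then unique at all temperatures, and translation-invariant chains obey a thermal area law. In two dimensions no continuous symmetry is broken at any positive temperature.
\end{abstract}
\maketitle

\section{Introduction}

The \textit{equilibrium states} of an infinite lattice system are its Dobrushin--Lanford--Ruelle (DLR) measures if the spins are classical, and its Kubo--Martin--Schwinger (KMS) states if they are quantum. Since the 1960s it has been understood that low dimension restricts these states severely. Systems with rapidly decaying interactions have two basic properties:
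\begin{itemize}
\item[(P1)] in dimension $d=1$, there is exactly one equilibrium state at each positive temperature;
\item[(P2)] in dimension $d=2$, every equilibrium state at positive temperature is invariant under the continuous internal symmetries of the interaction.
\end{itemize}
We study these properties for interactions that decay slowly. Let $\bL\subset\R^d$ be an infinite set whose points are at distance at least $1$ from each other. We consider formal Hamiltonians
\begin{equation}\label{ham}
H=\sum_{X\Subset\bL}\Psi_X+\sum_{a=1}^m\ \sum_{\{x,y\}\subset\bL}\frac{J^a_{xy}}{2}\Big((q^a_x)^*q^a_y+(q^a_y)^*q^a_x\Big).
\end{equation}
Here $q^a_x$ is an observable at the site $x$ with $\|q^a_x\|\le1$. The couplings $J^a_{xy}=J^a_{yx}$, $x\ne y$, are real, and for some $C<\infty$ and $\alpha>d$,
\begin{equation}\label{decay}
|J^a_{xy}|\le C|x-y|^{-\alpha}.
\end{equation}
Positive couplings are antiferromagnetic. The terms $\Psi_X$ form the short-range part. We assume that, for some $k\geq2$,
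\begin{equation}\label{short}
\Psi_X=0\ \text{ if }|X|>k,\qquad \sup_x\|\Psi_{\{x\}}\|<\infty,\qquad
B:=\sup_x\sum_{X\ni x}(\diam X)^d\,\|\Psi_X\|<\infty .
\end{equation}
These assumptions are in force throughout. The following is classical.

\begin{thm}\cite{Ruelle,Araki,Kishimoto,MW,Pfister,FP}\label{known}
Let $\bL=\Z^d$, let $\Psi$ have finite range, and let \eqref{ham} be translation invariant. Suppose that $\alpha>2d$. Then:
\begin{itemize}
\item[(i)] if $d=1$, property {\rm (P1)} holds;
\item[(ii)] if $d=2$ and the interaction is smooth, property {\rm (P2)} holds.
\end{itemize}
\end{thm}

Part (ii) extends to $\alpha=4$ \cite{Pfister,BPK,Bruno}. For quantum chains with $\alpha>2$, Scandi and Alhambra \cite{SA} have recently added analyticity of the free energy. No condition on $|J_{xy}|$ alone can reach smaller exponents. Indeed, for the ferromagnet $J_{xy}=-|x-y|^{-\alpha}$, (P1) fails when $1<\alpha\le2$ \cite{Dyson,FS}, and (P2) fails when $2<\alpha<4$ \cite{KP,FILS}.

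For the antiferromagnet $J_{xy}=+|x-y|^{-\alpha}$, frustration is expected to restore both properties. This case includes the Haldane--Shastry chain, the antiferromagnetic Ising chains simulated with trapped ions, and the dipolar XY antiferromagnet realized with Rydberg atoms \cite{Chen}. The rigorous results are much more limited.
\begin{itemize}
\item Kerimov \cite{K93,K99} proved uniqueness for the classical one-dimensional lattice gas with a convex repulsive potential. That model has no quantum terms and no competing attraction.
\item Giuliani, Lebowitz and Lieb \cite{GLL} added a nearest-neighbour ferromagnetic coupling to the Ising chain and proved that the ground states are periodic stripes. At positive temperature they record uniqueness only for $\alpha>2$.
\item Van Enter \cite{vE} and Biskup, Chayes and Kivelson \cite{BCK} used the sign of the tail to rule out a spontaneous uniform magnetization. Bruno \cite{Bruno} ruled out ferromagnetic order for certain oscillating couplings. These results leave room for staggered or modulated order.
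\end{itemize}
To our knowledge, for antiferromagnetic tails at low temperature, (P1) has been open for quantum chains and for chains with competing interactions when $1<\alpha\le 2$, and (P2) has been open for $2<\alpha<4$.

We settle both questions under a one-sided condition. We call a family of couplings $J$ satisfying \eqref{decay} \textit{repulsive with constant} $\kappa\geq0$ if
\begin{equation}\label{rep}
\sum_{x\ne y}|x-y|^d\,J_{xy}\,f_xf_y\ \ge\ -\kappa\sum_xf_x^2
\qquad\text{for all finitely supported } f:\bL\to\R .
\end{equation}
The couplings $J_{xy}=|x-y|^{-\alpha}$ are repulsive for every $\alpha>d$ (Proposition \ref{examples}). Our main results are as follows.

\begin{mainthm}\label{A}
Let $d=1$ and $0<\beta<\infty$. Suppose that each $J^a$ is repulsive with constant $\kappa_a$, and put $C_0:=64\,(2kB+\sum_a\kappa_a)$. Then, for classical and for quantum spins:
\begin{itemize}
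\item[(i)] there is exactly one equilibrium state $\omega$ at inverse temperature $\beta$;
\item[(ii)] if $\bL=\Z$ and the interaction is translation invariant, the mutual information in $\omega$ of any two adjacent finite intervals is at most $\beta C_0$.
\end{itemize}
Moreover, let $\alpha>1$ and $J_0\in\R$, and define on $\{\pm1\}^{\Z_+}$
\[
\phi(\sigma)=\beta J_0\,\sigma_0\sigma_1-\beta\sum_{n\ge1}\frac{\sigma_0\sigma_n}{n^\alpha},\qquad
\La_\phi f(\sigma)=\sum_{s=\pm1}e^{\phi(s\sigma)}f(s\sigma).
\]
\begin{itemize}
\item[(iii)] The dual operator $\La_\phi^*$ has a unique eigenprobability $\nu$ for the spectral radius $e^{P(\phi)}$, and $\La_\phi$ has a non-negative eigenfunction in $L^1(\nu)$ for this eigenvalue.
\end{itemize}
\end{mainthm}

\begin{mainthm}\label{B}
Let $d=2$ and $0<\beta<\infty$. Let $(R_t)_{t\in\R}$ be a continuous symmetry of \eqref{ham} in the sense of Definition \ref{sym}, so that $R_t(q^a_x)=e^{in_at}q^a_x$ for some $n_a\in\R$. Suppose that $J^a$ is repulsive whenever $n_a\neq0$. Then every equilibrium state $\omega$ at inverse temperature $\beta$ satisfies $\omega\circ R_t=\omega$ for all $t$.
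\end{mainthm}

\begin{remark}
\begin{itemize}
\item[(i)] Theorem \ref{A}(i) applies, for all $\alpha>1$, to the quantum chains
\[
H=\sum_{x<y}\frac{c_1S^1_xS^1_y+c_2S^2_xS^2_y+c_3S^3_xS^3_y}{|x-y|^\alpha}+\sum_X\Psi_X,\qquad c_1,c_2,c_3\ge0,
\]
of any spin. The part $\Psi$ may contain fields and ferromagnetic couplings of any bounded strength, and need not be translation invariant. The one-dimensional model of \cite{GLL} is also covered. Theorem \ref{B} applies, for all $\alpha>2$, to the XY and Heisenberg antiferromagnets on any planar lattice; take $q_x$ proportional to $S^1_x-iS^2_x$.
\item[(ii)] The range $\alpha>d$ is the whole range in which a power law is summable. By the ferromagnetic examples above, the sign condition cannot be dropped. For translation-invariant $J\le0$ on $\Z^d$, testing \eqref{rep} on large boxes shows that it is the usual condition $\sum_x|x|^d|J_{0x}|<\infty$.
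\item[(iii)] The area law of \cite{WVHC} bounds the mutual information by the norm of the interaction across the cut, which is unbounded for $\alpha\le2$. The extension to slower decay in \cite{KKS} relies on a clustering hypothesis. Theorem \ref{A}(ii) needs none. For $J_0=0$ and small $\beta$, Theorem \ref{A}(iii) is due to \cite{EFMV}.
\item[(iv)] We prove neither analyticity of the free energy nor a rate of decay of correlations.
\end{itemize}
\end{remark}

Our starting point is the work of Makhmudov \cite{M}, which builds on \cite{EFMV}. There the Gibbs measure of the Dyson chain in a field is compared with the measure obtained by deleting all bonds across one point. The energy of these bonds diverges. The key observation of \cite{M} is that, once its mean is subtracted, the relative entropy of the two measures can be controlled by square-summable quantities. This control comes from Gaussian concentration, and so requires Dobrushin's uniqueness condition.

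We follow the same scheme: cut, centre, and bound the relative entropy by a quadratic expression. Concentration is not available to us, since uniqueness is what we want to prove. Instead we centre with a second copy of the system, and exchange the two copies inside an interval. The long-range part of the entropy is then exactly a quadratic form in the difference of the copies. For a fixed interval this form has no sign. The new step is to choose the interval at random, by stereographic projection, so that the averaged form is the one in \eqref{rep}. In the plane the same projection gives a random rotation field with the same effect. Deducing the equality of two states from a bounded relative entropy is an old idea \cite{Araki,BLP,FP}. Exchanging parts of two copies is also familiar, for example from \cite{Sheffield}.

The paper is arranged as follows. Section \ref{sec:states} collects the facts we need on equilibrium states and relative entropy. Section \ref{sec:rep} discusses the condition \eqref{rep}. In Section \ref{sec:cuts} we construct the random intervals and the rotation fields. Sections \ref{sec:A} and \ref{sec:B} contain the proofs of Theorems \ref{A} and \ref{B}.

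\section{Interactions and equilibrium states}\label{sec:states}

We treat classical and quantum spins together. In the \textit{quantum case} the algebra of one site is $M_N(\mathbb C)$. In the \textit{classical case} it is $C(E)$, where $E$ is a compact metric space with an a priori probability measure $\lambda$. We write $\A_V$ for the tensor product over a finite set $V\Subset\bL$, and $\A$ for the norm closure of $\bigcup_V\A_V$. In the classical case the states on $\A$ are the probability measures on $E^\bL$.

The terms of \eqref{ham} define an interaction $\Phi$, that is, a family of self-adjoint elements $\Phi_X\in\A_X$. By \eqref{decay} and \eqref{short},
\[
\Phi_X=0\ \text{ for }|X|>k,\qquad \sup_x\sum_{X\ni x}\|\Phi_X\|<\infty .
\]
In the quantum case $\Phi$ therefore generates a dynamics, whose generator acts on local observables by $\delta(A)=i\sum_X[\Phi_X,A]$ \cite[Theorem 6.2.4]{BR}. We let $\G(\beta\Phi)$ be the set of its $\beta$-KMS states. In the classical case $\G(\beta\Phi)$ is the set of DLR measures for $\beta\Phi$ and $\lambda$.

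\begin{thm}\cite[Sections 5.3 and 6.2]{BR}, \cite[Chapters 4 and 7]{Georgii}\label{facts}
The set $\G(\beta\Phi)$ is non-empty, convex and weak$^*$ compact. Distinct extreme points $\omega_1,\omega_2$ are disjoint (in the classical case, mutually singular), so that $\|\omega_1-\omega_2\|=2$.
\end{thm}

The \textit{doubled system} has algebra $\A\otimes\A$ and interaction $\Phi^{(2)}_X=\Phi_X\otimes1+1\otimes\Phi_X$. It is again a system of the above kind. If $\omega_1,\omega_2\in\G(\beta\Phi)$, then $\omega_1\otimes\omega_2\in\G(\beta\Phi^{(2)})$, as one sees by checking the KMS or DLR condition on product observables.

Let $S_V(\omega_1|\omega_2)\in[0,\infty]$ be the relative entropy of the restrictions of two states to $\A_V$. It is jointly convex and lower semicontinuous. It is invariant under automorphisms of $\A_V$, and does not increase under restriction to a subalgebra or under a measurement \cite{OP}. For disjoint $V$ and $W$, the \textit{mutual information} in $\omega$ is $S_{V\cup W}(\omega\,|\,\omega_V\otimes\omega_W)$, where $\omega_V$ and $\omega_W$ are the restrictions of $\omega$.

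\begin{lem}\label{equal}
If $\omega_1,\omega_2$ are extreme in $\G(\beta\Phi)$ and $\sup_VS_V(\omega_1|\omega_2)<\infty$, then $\omega_1=\omega_2$.
\end{lem}
\begin{proof}
Otherwise Theorem \ref{facts} gives local observables $0\le A_n\le1$ with $\omega_1(A_n)\to1$ and $\omega_2(A_n)\to0$. The relative entropy of the Bernoulli laws with these means tends to infinity. By monotonicity it is at most $\sup_VS_V(\omega_1|\omega_2)$, a contradiction.
\end{proof}

A \textit{local transformation} is an automorphism $T$ of $\A$ of the following form, for some $\Lambda\Subset\bL$. In the quantum case $T(A)=U^*AU$ with a unitary $U\in\A_\Lambda$. In the classical case $T(A)=A\circ g$, where $g$ is a homeomorphism of $E^\Lambda$ that preserves $\lambda^{\otimes\Lambda}$. The associated change of energy is the norm convergent sum
\[
\Delta_T:=\sum_{X\Subset\bL}\big(T(\Phi_X)-\Phi_X\big).
\]

\begin{prop}\label{entropy}
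For every $\omega\in\G(\beta\Phi)$, every local transformation $T$ and every $V\Subset\bL$,
\begin{equation}\label{ent}
0\le S_V(\omega\circ T\,|\,\omega)\le\beta\,\omega(\Delta_T).
\end{equation}
\end{prop}
\begin{proof}
By monotonicity it suffices to know that the relative entropy on all of $\A$ equals $\beta\omega(\Delta_T)$. In the classical case, the DLR equation in $\Lambda$ shows that the density of $\omega\circ T$ with respect to $\omega$ takes the value $e^{\beta\Delta_T(\sigma)}$ at the point $g(\sigma)$. Integrating its logarithm gives the claim.

In the quantum case we use the following identity \cite[Theorem 1.1]{JP}; see also \cite{FP}. If $\omega$ is a $\beta$-KMS state and $U$ is a unitary in the domain of $\delta$, then Araki's relative entropy of $\omega(U^*\cdot U)$ with respect to $\omega$ equals $-i\beta\,\omega(U^*\delta(U))$. For local $U$ we have $-iU^*\delta(U)=\Delta_T$.
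\end{proof}

It remains to define continuous symmetries. Let $(\rho_t)_{t\in\R}$ be a group of automorphisms of the algebra of one site. In the quantum case $\rho_t(A)=e^{-itG}Ae^{itG}$ with a Hermitian matrix $G$. In the classical case $\rho_t$ is induced by a continuous flow on $E$ that preserves $\lambda$. For $\theta\in\R^\bL$ put $T_\theta=\bigotimes_x\rho_{\theta_x}$. This is a local transformation if $\theta$ has finite support. We write $R_t$ for $T_\theta$ with $\theta\equiv t$.

\begin{defin}\label{sym}
The group $(R_t)$ is a \textbf{continuous symmetry} of \eqref{ham} if $R_t(\Psi_X)=\Psi_X$ and $R_t(q^a_x)=e^{in_at}q^a_x$ for some $n_a\in\R$ and all $t,X,x,a$, and if there is $K<\infty$ such that, for all $\theta$ and $X$,
\begin{equation}\label{smooth}
\|T_\theta(\Psi_X)+T_{-\theta}(\Psi_X)-2\Psi_X\|\le K\,\|\Psi_X\|\max_{x,y\in X}|\theta_x-\theta_y|^2 .
\end{equation}
\end{defin}

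In the quantum case \eqref{smooth} is automatic. Indeed, fix $x_0\in X$ and put $Q=\sum_{x\in X}(\theta_x-\theta_{x_0})G_x$. By invariance, $T_{\pm\theta}(\Psi_X)=e^{\mp iQ}\Psi_Xe^{\pm iQ}$. The left side of \eqref{smooth} is thus at most $\|[Q,[Q,\Psi_X]]\|\le4\|Q\|^2\|\Psi_X\|$, and $K=4k^2\|G\|^2$ works. In the classical case \eqref{smooth} is a smoothness assumption. By Bernstein's inequality, it holds for rotations of unit vector spins if the $\Psi_X$ are polynomials of bounded degree.

\section{The repulsivity condition and its corollaries}\label{sec:rep}

Condition \eqref{rep} is preserved under sums, under multiplication by positive constants, and under restriction to subsets of $\bL$. It holds whenever $\sup_x\sum_y|x-y|^d|J_{xy}|<\infty$, because $2|f_xf_y|\le f_x^2+f_y^2$. The next proposition gives examples in which these sums diverge.

\begin{prop}\label{examples}
\begin{itemize}
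\item[(i)] For every $\alpha>d$, the couplings $J_{xy}=|x-y|^{-\alpha}$ are repulsive.
\item[(ii)] Let $\bL=\Z$ and let $J_{xy}=J(|x-y|)$ satisfy \eqref{decay}. If the sequence $nJ(n)$ is convex for large $n$, then $J$ is repulsive.
\end{itemize}
\end{prop}
\begin{proof}
(i) Put $\eta=\alpha-d>0$ and $c=1/\Gamma(\eta/2)$. For $r>0$,
\[
r^{-\eta}=c\int_0^1t^{\eta/2-1}e^{-tr^2}dt+c\int_1^\infty t^{\eta/2-1}e^{-tr^2}dt=:K_1(r)+K_2(r).
\]
The kernel $K_1(|x-y|)$ is a mixture of Gaussian kernels. It is therefore positive semidefinite, and its diagonal entries equal $2c/\eta$. For $r,t\ge1$ we have $tr^2\ge t+r^2-1$, so $0\le K_2(r)\le e^{1-r^2}$ for $r\geq 1$. Hence \eqref{rep} holds with
\[
\kappa=\frac{2c}{\eta}+\sup_x\sum_{y\ne x}e^{1-|x-y|^2}<\infty .
\]

(ii) By linear extrapolation, $nJ(n)$ agrees for large $n$ with a convex sequence $(b_n)_{n\ge0}$ that tends to $0$. By P\'olya's criterion the kernel $b_{|x-y|}$ is positive semidefinite. It differs from the matrix in \eqref{rep} by a bounded band matrix.
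\end{proof}

We use repulsivity only through the following consequence.

\begin{lem}\label{positivity}
Let $J$ be repulsive with constant $\kappa$. Let $h$ be a real positive semidefinite kernel on $\bL$ with $\sum_{x\ne y}|x-y|^d|J_{xy}h(x,y)|<\infty$. If $\omega$ is a state and $\|A_x\|\le c$ for all $x$, then
\[
-\sum_{x\ne y}|x-y|^dJ_{xy}\,h(x,y)\,\omega(A_x^*A_y)\le\kappa\,c^2\sum_xh(x,x).
\]
\end{lem}
\begin{proof}
Fix $F\Subset\bL$. The matrix $(\omega(A_x^*A_y))_{x,y\in F}$ is positive semidefinite. By Schur's product theorem, so is $M_{xy}=h(x,y)\,\omega(A_x^*A_y)$. Thus $M$ is a finite sum of matrices of the form $\overline{f_x}f_y$. Applying \eqref{rep} to the real and imaginary parts of each $f$ gives
\[
-\sum_{x\ne y\in F}|x-y|^dJ_{xy}M_{xy}\le\kappa\operatorname{tr}M\le\kappa\,c^2\sum_xh(x,x).
\]
Now let $F$ increase to $\bL$. The series on the left converges absolutely.
\end{proof}

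\section{Construction of the random intervals and rotation fields}\label{sec:cuts}

Let $d\in\{1,2\}$ and fix a scale $L\ge1$. Let $p:\R^d\to S^d\subset\R^{d+1}$ be the inverse stereographic projection at this scale, and $\np$ the north pole:
\[
p(x)=\frac{(2Lx,\ |x|^2-L^2)}{L^2+|x|^2},\qquad \np=(0,\dots,0,1).
\]
For fixed $x$ we have $p(x)\to-\np$ as $L\to\infty$. The chordal distances are
\begin{equation}\label{chord}
D(x,y):=|p(x)-p(y)|=\frac{2L\,|x-y|}{\sqrt{(L^2+|x|^2)(L^2+|y|^2)}},\qquad
|p(x)-\np|=\frac{2L}{\sqrt{L^2+|x|^2}} .
\end{equation}
What matters for us is that they factorize:
\begin{equation}\label{factor}
D(x,y)^d=|x-y|^d\,w(x)\,w(y),\qquad w(x):=\Big(\frac{2L}{L^2+|x|^2}\Big)^{d/2}.
\end{equation}
For $X\Subset\bL$ write $D(X)=\max_{x,y\in X}D(x,y)$.

\begin{lem}\label{sums}
For every $L\ge1$:
\begin{itemize}
\item[(i)] $\sum_{x\in\bL}w(x)^2\le64$;
\item[(ii)] $\sum_X\|\Psi_X\|\,D(X)^d\le64B$;
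\item[(iii)] $\sum_{x\ne y}|J_{xy}|\,D(x,y)^d<\infty$ whenever $J$ satisfies \eqref{decay}.
\end{itemize}
\end{lem}
\begin{proof}
(i) If $|x-x'|\le\frac12$, then $L^2+|x'|^2\le2(L^2+|x|^2)$, so $w(x)^2\le2^dw(x')^2$. The open balls of radius $\frac12$ around the points of $\bL$ are disjoint. Their volume is $1$ for $d=1$ and $\pi/4$ for $d=2$. The integral of $w^2$ over $\R^d$ is $2\pi$ for $d=1$ and $4\pi$ for $d=2$. So the sum is at most $4\pi$, respectively $64$.

(ii) By \eqref{factor}, $D(X)^d\le(\diam X)^d\sum_{x\in X}w(x)^2$. Exchange the two sums, and use \eqref{short} and (i).

(iii) Here the constants may depend on $L$. Put $\eta=\min\{\alpha-d,d/2\}$. Then
\[
|J_{xy}|D(x,y)^d\le C|x-y|^{-\eta}(1+|x|)^{-d}(1+|y|)^{-d}.
\]
By symmetry we may restrict to $|y|\le|x|$. Fix $x$ and sum $|x-y|^{-\eta}(1+|y|)^{-d}$ over $y\neq x$. The points with $|y|\le|x|/2$ contribute at most $C(1+|x|)^{-\eta}\log(2+|x|)$. The remaining points contribute at most $C(1+|x|)^{-d}(1+|x|)^{d-\eta}$. Finally, $\sum_x(1+|x|)^{-d-\eta}\log(2+|x|)<\infty$.
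\end{proof}

Now let $d=1$. Choose $v$ uniformly on the unit circle and, independently, $s$ uniformly in $[-1,1]$. Consider the random line $\{z\in\R^2:z\cdot v=s\}$, and define
\[
\Lambda:=\{x\in\bL:\ \text{the line separates } p(x) \text{ from }\np\}.
\]
Almost surely the line avoids $\np$ and all the points $p(x)$, $x\in\bL$. In that case $\Lambda$ is the intersection of $\bL$ with a bounded, possibly empty, interval. We say that $\Lambda$ \textit{splits} $X$ if $X$ meets both $\Lambda$ and its complement.

\begin{lem}\label{interval}
For all $x,y\in\bL$ and all non-empty $X,V\Subset\bL$,
\[
\Pb(\Lambda\text{ splits }\{x,y\})=\frac{D(x,y)}\pi,\qquad
\Pb(\Lambda\text{ splits }X)\le\frac{|X|\,D(X)}\pi,\qquad
\liminf_{L\to\infty}\Pb(V\subset\Lambda)\ge\frac2\pi .
\]
\end{lem}
\begin{proof}
Two points $z,z'$ of the unit circle are separated by the line with probability
\[
\tfrac12\,\E\,|(z-z')\cdot v|=\frac{|z-z'|}{\pi}.
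\]
This is Crofton's formula, and it gives the first statement. The second follows from a union bound. For the third, fix $x_0\in V$. Then
\[
\Pb(V\subset\Lambda)\ge\frac1\pi\Big(|p(x_0)-\np|-\sum_{y\in V}D(x_0,y)\Big),
\]
and the right side tends to $2/\pi$ by \eqref{chord}.
\end{proof}

For $d=2$ the rotation angles will be linear functions of $p(x)-\np$. We need a version of this field with finite support. For $M\ge L$ define
\[
\chi(x)=\min\{1,(2-|x|/M)_+\},\qquad P_M(x)=\chi(x)\,\big(p(x)-\np\big).
\]

\begin{lem}\label{cutoff}
For all $M\ge L$ and all $x,y$, we have $|P_M(x)-P_M(y)|\le4D(x,y)$.
\end{lem}
\begin{proof}
Assume $|x|\le|y|$, and write
\[
P_M(x)-P_M(y)=\chi(x)\big(p(x)-p(y)\big)+\big(\chi(x)-\chi(y)\big)\big(p(y)-\np\big).
\]
The first term has norm at most $D(x,y)$. The second vanishes unless $|x|\le2M$, and in that case $\sqrt{L^2+|x|^2}\le\sqrt5\,M$. By \eqref{chord}, its norm is then at most
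\[
\frac{|x-y|}{M}\cdot\frac{2L}{\sqrt{L^2+|y|^2}}\le\sqrt5\,D(x,y).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{A}}\label{sec:A}

\textbf{Part (i):} Let $\omega_1,\omega_2\in\G(\beta\Phi)$ and put $\Omega=\omega_1\otimes\omega_2\in\G(\beta\Phi^{(2)})$. For $\Lambda\Subset\bL$, let $T_\Lambda$ exchange the two copies at every site of $\Lambda$. This is a local transformation of the doubled system, and $T_\Lambda^2$ is the identity. Write $\Delta_\Lambda$ for its change of energy. By Proposition \ref{entropy}, $\Omega(\Delta_\Lambda)\ge0$. We prove two claims.

\medskip\noindent
\textbf{Claim 1:} \textit{If $V\subset\Lambda$, then $S_V(\omega_2|\omega_1)\le\beta\,\Omega(\Delta_\Lambda)$.}

\medskip\noindent
\textbf{Claim 2:} \textit{For the random interval $\Lambda$ of Section \ref{sec:cuts} and every $L\ge1$,}
\begin{equation}\label{mainbound}
\E\,\Omega(\Delta_\Lambda)\le\frac2\pi\,C_0 .
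\end{equation}

\medskip
On the subalgebra $\A_V\otimes1$, the states $\Omega\circ T_\Lambda$ and $\Omega$ restrict to $\omega_2$ and $\omega_1$. So Claim 1 follows from \eqref{ent} and monotonicity.

We turn to Claim 2. Each term of $\Phi^{(2)}$ is symmetric in the two copies. It is therefore unchanged by $T_\Lambda$ unless $\Lambda$ splits its support. A short-range term that is split changes by at most $4\|\Psi_X\|$ in norm. By Lemmas \ref{interval} and \ref{sums}(ii), these terms contribute to the left side of \eqref{mainbound} at most
\begin{equation}\label{shortpart}
\sum_X4\|\Psi_X\|\,\frac{k\,D(X)}{\pi}\le\frac2\pi\cdot64\cdot2kB .
\end{equation}

Next fix an index $a$ and drop it from the notation. Write $q_x$ for $q_x\otimes1$ and $q_x'$ for $1\otimes q_x$, and put
\[
\tau_x:=q_x-q'_x,\qquad \|\tau_x\|\le2 .
\]
If $\Lambda$ splits $\{x,y\}$, then $T_\Lambda$ changes $q_x^*q_y+(q'_x)^*q'_y$ by
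\[
(q'_x)^*q_y+q_x^*q'_y-q_x^*q_y-(q'_x)^*q'_y=-\tau_x^*\tau_y .
\]
Hence the terms with index $a$ contribute to $\Delta_\Lambda$ exactly
\[
-\frac12\sum_{x\ne y}J_{xy}\,\mathbf 1\{\Lambda\text{ splits }\{x,y\}\}\,\tau_x^*\tau_y .
\]
By Lemmas \ref{interval} and \ref{sums}(iii), we may average over $\Lambda$ term by term. Using \eqref{factor}, then Lemma \ref{positivity} with $h(x,y)=w(x)w(y)$, and then Lemma \ref{sums}(i), we find that the contribution to the left side of \eqref{mainbound} is
\begin{equation}\label{longpart}
-\frac1{2\pi}\sum_{x\ne y}|x-y|\,J_{xy}\,w(x)w(y)\,\Omega(\tau_x^*\tau_y)
\le\frac{4\kappa_a}{2\pi}\sum_xw(x)^2\le\frac2\pi\cdot64\,\kappa_a .
\end{equation}
Adding \eqref{shortpart} and the bounds \eqref{longpart} for all $a$ proves Claim 2.

Since $\Omega(\Delta_\Lambda)\ge0$ for every $\Lambda$, the two claims give
\[
\Pb(V\subset\Lambda)\,S_V(\omega_2|\omega_1)\le\frac2\pi\,\beta C_0
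\]
for every $V\Subset\bL$. Let $L\to\infty$. By Lemma \ref{interval}, $S_V(\omega_2|\omega_1)\le\beta C_0$, uniformly in $V$. By Lemma \ref{equal}, $\G(\beta\Phi)$ has only one extreme point. By Theorem \ref{facts} and the Krein--Milman theorem, it consists of a single state $\omega$.

\bigskip

\textbf{Part (ii):} By uniqueness, $\omega$ is translation invariant. Let $I_n$ be the mutual information of two adjacent intervals of $n$ sites each. By monotonicity it suffices to show that $I_n\le\beta C_0$ for all $n$.

Take $\Omega=\omega\otimes\omega$. Let $\Lambda\subset\Z$ be a finite interval with at least $n$ sites and with left endpoint $l$. Put
\[
V=[l-n,l-1],\qquad W=[l,l+n-1]\subset\Lambda,\qquad Y=V\cup\Lambda .
\]
The map $T_\Lambda$ is an involutive automorphism of $\A_Y\otimes\A_Y$. Together with \eqref{ent}, this gives
\[
S_Y(\Omega\,|\,\Omega\circ T_\Lambda)=S_Y(\Omega\circ T_\Lambda\,|\,\Omega)\le\beta\,\Omega(\Delta_\Lambda).
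\]
On $\A_{V\cup W}\otimes1$, the state $\Omega$ restricts to $\omega_{V\cup W}$, and $\Omega\circ T_\Lambda$ restricts to $\omega_V\otimes\omega_W$. Therefore $I_n\le\beta\,\Omega(\Delta_\Lambda)$. Averaging over the random interval and using Claim 2, we obtain
\[
\Pb\big([0,n-1]\subset\Lambda\big)\,I_n\le\frac2\pi\,\beta C_0 .
\]
Letting $L\to\infty$ and using Lemma \ref{interval} completes the proof.

\bigskip

\textbf{Part (iii):} Consider classical Ising spins with the pair interaction
\[
\Phi_{\{x,y\}}=\big(|x-y|^{-\alpha}-J_0\mathbf 1\{|x-y|=1\}\big)\,\sigma_x\sigma_y .
\]
By Proposition \ref{examples} and Part (i), it has a unique Gibbs measure $\mu$ on $\Z$ and a unique Gibbs measure $\nu$ on $\Z_+$. We have $\phi=-\beta\sum_{0\in X\Subset\Z_+}\Phi_X$, so the Gibbs measures on $\Z_+$ are exactly the eigenprobabilities of $\La_\phi^*$ for $e^{P(\phi)}$; see \cite[Theorem 4.8]{CLS} and \cite[Section 2.2]{EFMV}. This proves the first assertion.

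Let $\mu_+$ be the restriction of $\mu$ to $\Z_+$. By uniqueness, $\mu$ is invariant under translations and under the global spin flip. By \cite[Proposition 3.1]{EFMV}, if a shift-invariant probability measure is absolutely continuous with respect to $\nu$, then its density is an eigenfunction of $\La_\phi$ for $e^{P(\phi)}$. So it remains to prove that $\mu_+\ll\nu$.

Put $\Lambda_n=[0,n-1]$ and $W_n=\sum_{x\in\Lambda_n,\,y\notin\Lambda_n}\Phi_{\{x,y\}}$, and take $\Omega=\mu\otimes\mu$. Since $\mu(\sigma_x)=0$,
\[
e_n:=\Omega(\Delta_{\Lambda_n})=-2\mu(W_n)\ge0 .
\]
With $e_0=0$, translation invariance and Claim 2 give $\E\,e_{|\Lambda|}\le2C_0/\pi$. By Lemma \ref{interval}, $\inf_{j\ge n}e_j\le C_0$ for every $n$. Thus $\liminf_ne_n\le C_0$.

Let $\nu_n$ be the Gibbs distribution in $\Lambda_n$ with free boundary condition, and $\gamma^\xi_n$ the one with boundary condition $\xi$. By spin-flip symmetry, $\nu_n(W_n(\cdot,\xi))=0$. So Jensen's inequality gives
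\[
S_{\Lambda_n}(\gamma_n^\xi\,|\,\nu_n)=-\beta\gamma_n^\xi\big(W_n(\cdot,\xi)\big)-\log\nu_n\big(e^{-\beta W_n(\cdot,\xi)}\big)\le-\beta\gamma_n^\xi\big(W_n(\cdot,\xi)\big).
\]
Integrate over $\xi$ with respect to $\mu$. The DLR equation and convexity yield $S_{\Lambda_n}(\mu|\nu_n)\le\beta e_n/2$.

Every weak limit point of $(\nu_n)$ is a Gibbs measure on $\Z_+$, so $\nu_n\to\nu$. By monotonicity and lower semicontinuity, $S_V(\mu_+|\nu)\le\beta C_0/2$ for all $V\Subset\Z_+$. By de la Vall\'ee Poussin's theorem, the martingale formed by the densities of $\mu_+$ with respect to $\nu$ on the volumes $\Lambda_n$ is uniformly integrable. Hence $\mu_+\ll\nu$. \qed

\section{Proof of Theorem \ref{B}}\label{sec:B}

By the Krein--Milman theorem, we may assume that $\omega$ is extreme in $\G(\beta\Phi)$. Let $u$ be a standard Gaussian vector in $\R^3$. For $M\ge L\ge1$ define the random, finitely supported field
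\[
\theta_x=u\cdot P_M(x),\qquad x\in\bL .
\]
Write $\Delta_\theta$ for the change of energy under $T_\theta$. For each $a$ with $n_a\ne0$, let $\kappa_a$ be the constant in \eqref{rep}. The analogue of Claim 2 is the following.

\medskip\noindent
\textbf{Claim 3:} \textit{For every $L\ge1$,}
\[
\limsup_{M\to\infty}\E\,\omega(\Delta_\theta)\le C_1:=1536\,KB+16\sum_{a:\,n_a\ne0}n_a^2\,\kappa_a .
\]

\medskip
For fixed $M$, the series defining $\Delta_\theta$ converges absolutely and uniformly in $u$. Since $u$ and $-u$ have the same law,
\[
\E\,\omega(\Delta_\theta)=\tfrac12\,\E\,\omega(\Delta_\theta+\Delta_{-\theta}).
\]
As in \cite{Pfister,FP}, this removes the terms of first order in $\theta$.

By Lemma \ref{cutoff}, $|\theta_x-\theta_y|\le4|u|D(x,y)$. By \eqref{smooth} and Lemma \ref{sums}(ii), the short-range terms contribute to $\E\,\omega(\Delta_\theta)$ at most
\[
\tfrac12\,K\cdot16\,\E|u|^2\sum_X\|\Psi_X\|D(X)^2\le24K\cdot64B=1536\,KB .
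\]

The terms with $n_a=0$ are unchanged by $T_\theta$. Fix $a$ with $n:=n_a\ne0$ and drop it from the notation. We have $T_\theta(q_x^*q_y)=e^{in(\theta_y-\theta_x)}q_x^*q_y$. So the terms with index $a$ contribute to $\Delta_\theta+\Delta_{-\theta}$ exactly
\[
-\sum_{x\ne y}J_{xy}\big(1-\cos n(\theta_x-\theta_y)\big)\,q_x^*q_y .
\]
Taking the Gaussian expectation, their contribution to $\E\,\omega(\Delta_\theta)$ is
\[
-\frac12\sum_{x\ne y}J_{xy}\Big(1-e^{-n^2|P_M(x)-P_M(y)|^2/2}\Big)\,\omega(q_x^*q_y).
\]
By Lemma \ref{cutoff}, the bracket is at most $8n^2D(x,y)^2$. As $M\to\infty$, it tends to $1-e^{-n^2D(x,y)^2/2}$. By \eqref{factor}, this limit equals $|x-y|^2h(x,y)$, where
\[
h(x,y):=w(x)w(y)\int_0^{n^2/2}e^{-t|p(x)-p(y)|^2}\,dt .
\]
The kernel $h$ is positive semidefinite, because Gaussian kernels on $\R^3$ are, and $h(x,x)=n^2w(x)^2/2$. Lemma \ref{sums}(iii) justifies dominated convergence and verifies the summability hypothesis of Lemma \ref{positivity}. So the contribution converges to
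\[
-\frac12\sum_{x\ne y}|x-y|^2J_{xy}\,h(x,y)\,\omega(q_x^*q_y)\le\frac{\kappa_a\,n^2}{4}\sum_xw(x)^2\le16\,n^2\kappa_a .
\]
This proves Claim 3.

Now fix $V\Subset\bL$. For large $M$ and $x\in V$, the angle $\theta_x=u\cdot(p(x)-\np)$ does not depend on $M$. Neither, then, does the restriction of $\omega\circ T_\theta$ to $\A_V$. By \eqref{ent} and Claim 3,
\[
\E\,S_V(\omega\circ T_\theta\,|\,\omega)\le\beta C_1
\]
for every $L\geq 1$ and all sufficiently large $M$. As $L\to\infty$, each angle $u\cdot(p(x)-\np)$ with $x\in V$ tends to $\vartheta:=-2u_3$, a centred Gaussian variable of variance $4$. Lower semicontinuity and Fatou's lemma give
\[
\E\,S_V(\omega\circ R_\vartheta\,|\,\omega)\le\beta C_1 .
\]
Let $V$ increase to $\bL$. By monotone convergence, $\sup_VS_V(\omega\circ R_t|\omega)<\infty$ for Lebesgue-almost every $t\in\R$.

Since $R_t$ preserves the interaction, it maps $\G(\beta\Phi)$ affinely onto itself. So $\omega\circ R_t$ is extreme, and Lemma \ref{equal} shows that $\omega\circ R_t=\omega$ for almost every $t$. The map $t\mapsto\omega(R_t(A))$ is continuous for every local $A$. Hence the equality holds for all $t$. \qed

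\end{document}
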